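\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb,booktabs,hyperref}

\title{Determinantal Classifying Spaces of Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\renewcommand{\S}{\mathbb S}
\renewcommand{\O}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\Sv}{\mathcal S_{v_n}}
\newcommand{\ps}[1]{[\![#1]\!]}
\newcommand{\cov}[1]{\langle #1\rangle}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\mm}{/\!\!/}
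\newcommand{\co}{\colon\thinspace}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Pt}{Pt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\triv}{triv}
\DeclareMathOperator{\Spf}{Spf}

\begin{document}

\begin{abstract}
At chromatic height $n$, the space $K(\Z_p,n+1)$ plays the part of $BU(1)$. For $p\ge5$ and all $n\ge2$, we extend this analogy to a functor on compact connected Lie groups with torsion-free fundamental group. Its value on $G$ is a space whose Morava $E$--cohomology is the completed representation ring of $G$, extended to $E^*$. In particular, the determinantal analogues of $BU(m)$ sought by Peterson exist, and they are ordinary spaces. A simply connected group of rank $r$ also gives rise to a topological group whose $K(n)$--homology has rank $2^r$.
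\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be Morava $E$--theory of height $n$ at a prime $p$. By the calculations of Ravenel and Wilson~\cite{RW}, the formal group $\Spf E^0K(\Z_p,n+1)$ is multiplicative, and the stabilizer group acts on it through the determinant. At height $1$ this is the description of the $p$--adic $K$--theory of $BU(1)$ as a completed representation ring. Westerland~\cite{Westerland} and Peterson~\cite{Peterson} showed that much of the theory of line bundles carries over to height $n$ along with $K(\Z_p,n+1)$. Part of their dictionary appears in the upper half of Figure~\ref{Dictionary}.

\begin{figure}[h]
\begin{tabular}{@{}cc@{}}\toprule
height $1$ & height $n$\\ \midrule
$BU(1)$ & $K(\Z_p,n+1)$\\
$S^2$ & the determinantal sphere\\
$KU^\wedge_p$ & Westerland's spectrum $R$\\
the cells of $\mathbb C\mathrm P^\infty$ & Peterson's annular tower\\ \midrule
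$BU(m)$, $BG$ & the spaces $B_nU(m)$, $B_nG$ constructed here\\ \bottomrule
\end{tabular}
\caption{Some determinantal analogues}\label{Dictionary}
\end{figure}

Peterson singles out the problem of extending the dictionary to the spaces $BU(m)$, and of finding an unstable setting in which the new objects live~\cite[Section 4.4]{Peterson}. The splitting principle prescribes their cohomology: it should consist of the symmetric elements of $E^*(K(\Z_p,n+1)^m)$. For $m<p$ the Borel construction has this cohomology, just as in the work of Clark and Ewing~\cite{CE}. For $m\ge p$ it does not, since it has $B\Sigma_m$ as a retract. At height $1$ the unitary group supplies the right space, but there is no evident substitute at greater heights.

We show that the spaces exist nonetheless, and that they exist for other Lie groups as well. Write $\O_G$ for the completion of the complex representation ring of $G$ at $p$ and at the augmentation ideal. Our main result is the following.

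\begin{theorem*}
Let $p\ge5$ and $n\ge2$. There is a functor $B_n$, from compact connected Lie groups with torsion-free fundamental group to the homotopy category of pointed spaces, with the following properties.
\begin{enumerate}
\item There is a natural ring map $\O_G\to R^0B_nG$, and it induces an isomorphism
\[E^*\hot\O_G\cong E^*B_nG.\]
\item For a torus $T$ there is a natural $K(n)$--equivalence $K(\pi_1T\otimes\Z_p,n+1)\to B_nT$. If $T$ is a maximal torus of $G$, with Weyl group $W$, then restriction is an isomorphism
\[E^*B_nG\cong\bigl(E^*K(\pi_1T\otimes\Z_p,n+1)\bigr)^W.\]
\item The functor $B_n$ preserves finite products and identifies conjugate homomorphisms.
\item If $G$ is simply connected of rank $r$, then $B_nG$ is $K(n)$--equivalent to the classifying space of a topological group whose $K(n)$--homology has rank $2^r$.
\end{enumerate}
\end{theorem*}

\noindent No relation is assumed among $p$, $n$, and $|W|$. Applying the theorem to direct sums and tensor products of matrices gives:

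\begin{corollary*}
The space $\coprod_mB_nU(m)$ is a commutative semiring in the homotopy category. There are Chern classes with
\[E^*B_nU(m)=E^*\ps{c_1,\dots,c_m}.\]
They restrict to the elementary symmetric functions on $K(\Z_p,n+1)^m$ and obey the Whitney formula.
\end{corollary*}

The groups in part (4) are $K(n)$--locally stably dualizable in the sense of Rognes. He proposed looking for nonabelian examples with Eilenberg--Mac Lane spaces in the role of maximal tori, and he reports a rank one construction of Bergsaker which is conditional on the convergence of an Eilenberg--Moore spectral sequence~\cite[Remarks 2.4.8--9]{Rognes}. Part (4) is unconditional and covers every root system.

The simply connected case of the theorem is an instance of a realization result, which runs opposite to the usual passage $X\mapsto\Spf E^0X$ from spaces to formal schemes. The terms in its statement are explained in Definition~\ref{DefVariety}.

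\begin{theorem*}
Let $p\ge5$ and $n\ge2$. Every nilpotent formal $\delta$--variety $\O$ with an Adams operation determines a space with $E$--cohomology $E^*\hot\O$, functorially up to homotopy.
\end{theorem*}

The proof has three steps. We first lift $\O$ and its Adams operation to a commutative ring spectrum $A$. We then form the space of maps $A\to R$ which intertwine the Adams operations, and we compute the homology of its $v_n$--periodic part. Finally, we remove the lower chromatic layers of this space in a way that keeps the maximal torus.

\subsection{Sources of the method}

Bousfield realized modules with Adams operations at height $1$ as fibers of maps between infinite loop spaces~\cite{Bou99}. Section~\ref{NilpotentSection} follows his plan, with a spherical lift of the free $\delta$--ring in place of the infinite loop space. The $\delta$--structure on a flat ring spectrum is taken from Carmeli, Nikolaus, and Yuan~\cite{CNY}, and the question of lifting the free $\delta$--ring is recorded in~\cite{Szafarczyk}. Our framework for periodic spaces is that of Bousfield~\cite{Bou01} and Heuts~\cite{Heuts}. The comparison in Appendix~\ref{Appendix} adapts ideas of Kuhn~\cite{KuhnAQG}, Behrens--Rezk~\cite{BR}, and Heuts~\cite{Heuts,HeutsKoszul}.

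\subsection{Notational conventions}

Throughout, $p\ge5$, $n\ge2$, and $\ell$ is a positive integer which generates $\Z_p^\times$ topologically. We take $E$ over $\F_{p^n}$ and write $K=E/\mathfrak m$, so that $K_*X=K_*\otimes_{K(n)_*}K(n)_*X$. Both $K$ and $K(n)$ carry their commutative multiplications.

The $p$--complete sphere is $\S$, and $\hom$ denotes the function spectrum. An \emph{algebra} is an augmented $E_\infty$--algebra in $p$--complete spectra. For an algebra $B$, we write $I_B\subset\pi_0B$ for the augmentation ideal, $\Sigma B=\S\otimes_B\S$ for the suspension in algebras, and $\cot B$ for the cotangent fiber at the augmentation. Spaces are pointed, with $p$--local homotopy groups in degrees $\ge2$, and $Y\cov j$ is the $j$--connected cover of $Y$.

\section{Formal $\delta$--varieties over the sphere}

\subsection{Motivation: representation rings}

The Adams operations on $\O_G$ will serve two purposes. The operation $\psi^p$ will determine a commutative ring spectrum, and $\psi^\ell$ will be used to twist it by the determinant. We isolate this structure.

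\begin{definition}\label{DefVariety}
A \emph{formal $\delta$--variety} is an augmented ring $\O\cong\Z_p\ps{y_1,\dots,y_r}$, with augmentation ideal $I=(y_1,\dots,y_r)$, together with a ring endomorphism $\varphi(x)=x^p+p\delta(x)$ preserving $I$. The operation $\delta$ induces a linear endomorphism $\theta$ of $V=I/I^2$, and $\O$ is \emph{nilpotent} if $\theta$ is nilpotent on $V/p$. An \emph{Adams operation} on $\O$ is an augmented $\delta$--automorphism $\psi$ such that $\psi^{p-1}$ is unipotent on $V/p$.
\end{definition}

\begin{example}\label{LieExample}
Let $G$ be compact and connected with $\pi_1G$ torsion-free. Its commutator subgroup $G'$ is simply connected, and $S=G/G'$ is a torus with $\pi_1S=\pi_1G$. The fundamental representations of $G'$ extend to representations $\rho_1,\dots,\rho_r$ of $G$. With $y_a=\rho_a-\dim\rho_a$, highest weight theory gives
\[\O_G=\O_S\ps{y_1,\dots,y_r}=(\O_T)^W,\qquad \O_{G'}=\Z_p\ps{y_1,\dots,y_r}.\]
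By the Chern character, the eigenvalues of $\psi^k$ on $V$ are the numbers $k^{d_i}$, where the $2d_i$ are the degrees of the generators of $H^*(BG;\Q)$. So $\varphi=\psi^p$ makes $\O_G$ a formal $\delta$--variety, with Adams operation $\psi=\psi^\ell$. If $G$ is simply connected then every $d_i\ge2$, so the eigenvalues of $\theta$ lie in $p\Z_p$ and $\O_G$ is nilpotent.
\end{example}

\subsection{Flat spectra and the Segal conjecture}

All spectra in the rest of this section are $p$--complete. Call one \emph{flat} if it is a completed wedge of copies of $\S$, or equivalently if it is connective with mod $p$ homology concentrated in degree $0$. A flat spectrum has no homotopy in degrees $0<j<2p-3$. Products of flat spectra are flat, and a map of flat spectra which is injective or surjective on mod $p$ homology splits. In particular, every flat spectrum is a retract of a product of copies of $\S$.

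For a flat algebra $B$, the Segal conjecture therefore shows that $B^0BC_p$ is free over $\pi_0B$ on $1$ and the transfer class $[C_p]$. Write the total $p$th power of $x\in\pi_0B$ as
\[\varphi(x)-\delta(x)[C_p].\]
Then $\varphi$ is the Tate-valued Frobenius, so it is a ring map, and restriction to a point gives $\varphi(x)=x^p+p\delta(x)$. This is the natural $\delta$--structure of~\cite{CNY}. Let $t\co\Sigma^\infty B\Sigma_p\to\S$ be the class which restricts to $p-[C_p]$. The reduced part of the total power of $x$ is then $\delta(x)t$.

Next consider the monoid algebra $\S[x]$, augmented by $x\mapsto0$ and graded with $x$ in weight $1$. Its $i$--fold suspension is the suspension spectrum of the free strictly commutative monoid $\bigvee_m(S^i)^{\wedge m}/\Sigma_m$. Hence the weight $m$ part of $\cot\S[x]$ is the layer $\mathrm{Sp}^m\S/\mathrm{Sp}^{m-1}\S$ of the symmetric power filtration. We use the following facts about these layers.
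\begin{itemize}
\item The layer is trivial unless $m=p^j$, in which case it is denoted $\Sigma^jL(j)$. We have $L(0)=\S$ and $L(1)=\Sigma^\infty B\Sigma_p$, and the bottom cell of $L(j)$ has dimension $2p^j-2-j$~\cite{Nakaoka,MP}.
\item The Steinberg summand $M(j)$ of $\Sigma^\infty_+B(\Z/p)^j$ is $L(j)\vee L(j-1)$~\cite{MP}.
\item $K_*L(j)=0$ for $j>n$~\cite{Welcher}. Hence $K_*\cot\S[x]$ is finite-dimensional.
\end{itemize}

Say that $Z$ is \emph{$m$--negligible} if $\hom(Z,\S)$ is $m$--connective. The same is then true of $\hom(Z,P)$ for every flat $P$.

\begin{lemma}\label{Negligible}
The spectra $\cofib(t)$ and $\Sigma^{j-1}L(j)$, $j\ge2$, are $6$--negligible.
\end{lemma}
\begin{proof}
For an elementary abelian $p$--group $U$, the Segal conjecture~\cite{AGM} gives an equivalence
\[\hom(\Sigma^\infty_+BU,\S)\simeq\bigvee_{H\le U}\Sigma^\infty_+B(U/H),\]
which respects the action of $GL(U)$ on homology. In rank one it gives $\hom(L(1),\S)\simeq\S\{t\}\vee L(1)$. So the dual of $\cofib(t)$ is $\Sigma^{-1}L(1)$, which is $(2p-4)$--connective.

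Now let $U$ have rank $j+1$. The subgroups $H$ of rank $i$ contribute a representation induced from a parabolic subgroup with Levi factor $GL_i\times GL_{j+1-i}$, where $GL_i$ and the unipotent radical act trivially. The coinvariants of the Steinberg module $\mathrm{St}_{j+1}$ under this radical are $\mathrm{St}_i\otimes\mathrm{St}_{j+1-i}$, and $\mathrm{St}_i$ has no coinvariants when $i\ge2$. By Frobenius reciprocity, the dual of $M(j+1)$ has the mod $p$ homology of $M(j+1)\vee M(j)$. Its lowest cell is thus that of $L(j-1)$. Since $L(j)$ is a summand of $M(j+1)$, the dual of $\Sigma^{j-1}L(j)$ is $(2p^{j-1}-2j)$--connective. For $p\ge5$ and $j\ge2$, both bounds are at least $6$.
\end{proof}

\subsection{The free $\delta$--ring}

A graded algebra $B=\bigoplus_{w\ge0}B_w$ will always have $B_0=\S$. It has skeleta $B^{(w)}$, which agree with $B$ in weights $\le w$. They are defined by $B^{(0)}=\S$ and
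\[B^{(w)}=B^{(w-1)}\otimes_{\Sym(Z_w)}\S,\]
where $Z_w$ is the fiber of $(B^{(w-1)})_w\to B_w$, placed in weight $w$. We have $(\cot B)_w\simeq\Sigma Z_w$. Conversely, any map out of $(B^{(w-1)})_w$ can be used to define a next skeleton.

\begin{theorem}\label{FreeDelta}
There is a flat graded algebra $F$ with $\pi_0F=\Z_p[x_0,x_1,\dots]$, where $x_i$ has weight $p^i$ and $\delta(x_i)=x_{i+1}$, such that $(\cot F)_w$ is $5$--negligible for all $w\ge2$.
\end{theorem}
\begin{proof}
We deform the monoid algebra $N=\S[x_0,x_1,\dots]$, in which $\delta(x_i)=0$. Besides its weight, give each $x_i$ \emph{degree} $1$. We construct by induction graded algebras $F^{(w)}$ with an increasing filtration by degree, finite in each weight, together with:
\begin{itemize}
\item an equivalence $\gr F^{(w)}\simeq N^{(w)}$;
\item for $p^i\le w$, classes $x_i$ in filtration $1$ which lift the generators of $N$ and satisfy $\delta(x_{i-1})=x_i$.
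\end{itemize}
In weights $\le w$, such an algebra is the wedge of spheres indexed by the monomials in the $x_i$. We begin with the free algebra $F^{(1)}$ on $x_0$.

Let $w\ge2$ and put $\Lambda=(F^{(w-1)})_w$. Let $D$ be the wedge of spheres indexed by the monomials of weight $w$ and degree $\ge2$, together with a copy of $L(1)$ in degree $p$ if $w=p^k$. The monomials and the total power of $x_{k-1}$ define a filtered map $\tau\co D\to\Lambda$.

We claim that the cofiber of $\gr\tau$ is a finite wedge of spectra $\Sigma^{j-1}L(j)$ with $j\ge2$. The algebra $N^{(w-1)}$ is the tensor product of the skeleta of the $\S[x_i]$, so $\gr\Lambda$ has one summand for each monomial of weight $w$. A monomial involving at least two variables contributes a sphere. The monomial $x_i^m$ contributes the fiber of $\S\to(\cot\S[x])_m$. This fiber is zero if $m=1$, is $\S$ if $m$ is not a power of $p$, and is $\S\vee\Sigma^{j-1}L(j)$ if $m=p^j>1$. In each case the sphere is included by the monomial. For $m=p$ the fiber is $\Sym^p(\S)$, because $\S[x]$ has no cells in weights strictly between $1$ and $p$, and so this summand is accounted for by $D$. The claim follows.

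By Lemma~\ref{Negligible}, the cofiber of $D/\Fil_{e-1}D\to\Lambda/\Fil_{e-1}\Lambda$ is $6$--negligible for every $e$. A filtered map from $\Lambda$ to a sphere placed in degree $e$ is the same as a map $\Lambda/\Fil_{e-1}\Lambda\to\S$. Let $F_w$ be the filtered wedge of spheres indexed by all monomials of weight $w$. It follows that restriction along $\tau$ is a bijection on homotopy classes of filtered maps into $F_w$, and likewise after passing to associated graded objects.

Let $\lambda\co\Lambda\to F_w$ be the filtered map for which $\lambda\tau$ is the inclusion on monomials and is $x_kt$ on $L(1)$. Since $x_k$ has degree $1<p$, the map $\gr(\lambda\tau)$ vanishes on $L(1)$. Thus $\gr\lambda$ and the structure map $(N^{(w-1)})_w\to N_w$ agree on $\gr D$, and so they are homotopic. Using $\lambda$ to define $F^{(w)}$ completes the induction.

Let $F$ be the colimit, with its filtration forgotten. Then $(\cot F)_w=\cofib\lambda$ is built from $\Sigma\cofib\tau$ and from $\cofib(\lambda\tau)$, which is either $\cofib(t)$ or zero. It is therefore $5$--negligible.
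\end{proof}

We also write $F$ for the underlying ungraded algebra, the completed sum of the $F_w$.

\begin{corollary}\label{MapsFromF}
For a flat algebra $B$, evaluation at $x_0$ is a bijection $\pi_0\Map(F,B)\to I_B$, and every component of $\Map(F,B)$ is $2$--connected. If $B$ is graded, every element of $\pi_0B_1$ comes from a graded map.
\end{corollary}
\begin{proof}
Let $\overline B$ be the fiber of the augmentation. The statement holds for $\Map(F^{(1)},B)=\Omega^\infty\overline B$. For $w\ge2$, the space $\Map(F^{(w)},B)$ is the fiber of a map from $\Map(F^{(w-1)},B)$ to the $5$--connected space $\Omega^\infty\hom(Z_w,\overline B)$. So the tower is constant on homotopy in degrees $\le4$, and the Milnor sequence applies. The graded case is the same.
\end{proof}

Write $[b]\co F\to B$ for the map corresponding to $b\in I_B$.

\begin{lemma}\label{Linearization}
The function $b\mapsto\Sigma[b]$, from $I_B$ to the group $\pi_0\Map(\Sigma F,\Sigma B)$, is additive and vanishes on $I_B^2$. Hence so is $b\mapsto\cot[b]$.
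\end{lemma}
\begin{proof}
Let $C$ be any algebra. The elements $x_0\otimes1+1\otimes x_0$ and $x_0\otimes x_0$ of $\pi_0(F\otimes F)$ define two maps $\Map(F,C)^2\to\Map(F,C)$. By Corollary~\ref{MapsFromF}, the first is homotopic to the identity on each axis, and the second is null on each axis. So on the fundamental group $\pi_0\Map(\Sigma F,C)$ they induce the group law and the trivial map. Take $C=\Sigma B$.
\end{proof}

\subsection{Models}

A \emph{model} of a formal $\delta$--variety $\O$ is a flat algebra $A$ with $\pi_0A=\O$ as an augmented $\delta$--ring.

For an algebra $B$ and elements $y_1,\dots,y_r\in I_B$, let $B^\wedge_y=\lim_NB/(y_1^N,\dots,y_r^N)$ be the completion. It is the initial $y$--complete $B$--algebra. The $y_a$ act by zero on $\S$, so $B^\wedge_y\otimes_B\S\simeq\S$. Hence \emph{completion changes neither $\Sigma B$ nor $\cot B$}.

\begin{theorem}\label{Models}
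Let $\O=\Z_p\ps{y_1,\dots,y_r}$ be a formal $\delta$--variety, with $\delta(y_a)=f_a(y)$. Name the generators of $F^{\otimes r}$ also $y_1,\dots,y_r$, put $F'=(F^{\otimes r})^\wedge_y$, and form the cofiber sequence of algebras
\[F^{\otimes r}\xrightarrow{\ g\ }F'\longrightarrow A',\qquad g(y_a)=\delta(y_a)-f_a(y).\]
Then $A=(A')^\wedge_y$ is a model of $\O$. If $B$ is a model of any formal $\delta$--variety, the components of $\Map(A,B)$ are simply connected, and they correspond to the augmented $\delta$--maps $\O\to\pi_0B$.
\end{theorem}
\begin{proof}
The algebra $F'$ is the limit of a tower of split surjections of flat spectra. So it is flat, and $g$ exists. The addition formula for $\delta$ and its continuity show that $g(\delta^iy_a)-\delta^{i+1}y_a$ lies in the closed subring generated by the $\delta^jy_b$ with $j\le i$. Hence the mod $p$ homology of $F'/(y^N)$ is a polynomial ring over $\F_p[y]/(y^N)$ on the classes $g(\delta^iy_a)$. It follows that $A'/(y^N)$ is flat, with mod $p$ homology $\F_p[y]/(y^N)$. So $A$ is flat, $\pi_0A=\Z_p\ps y$, and $\delta(y_a)=f_a(y)$ in $\pi_0A$.

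The algebra $B$ is complete with respect to every element of $I_B$. Therefore $\Map(F',B)\simeq\Map(F^{\otimes r},B)$, and $\Map(A,B)\simeq\Map(A',B)$ is the fiber of $g^*$. By Corollary~\ref{MapsFromF}, the source and target of $g^*$ have $2$--connected components, and on $\pi_0=I_B^r$ it is the map $b\mapsto\delta(b)-f(b)$. Its zeros are the augmented $\delta$--maps out of $\O$.
\end{proof}

\begin{corollary}\label{Pairs}
Models are unique up to equivalence. The functor $\pi_0$ is an equivalence from the homotopy category of models equipped with an endomorphism to the category of formal $\delta$--varieties equipped with an endomorphism.
\end{corollary}
\begin{proof}
A map of flat algebras which is an isomorphism on $\pi_0$ is an equivalence, which gives uniqueness. The space of maps $(A,\psi)\to(B,\psi)$ is the homotopy equalizer of two self-maps of $\Map(A,B)$. The components of $\Map(A,B)$ are simply connected, so this equalizer commutes with $\pi_0$.
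\end{proof}

\subsection{Finiteness of cotangent fibers}

\begin{lemma}\label{Finiteness}
The $K_*$--module $K_*\cot F$ is finite-dimensional. So is $K_*\cot A$ for every model $A$. If $\psi\co A\to A$ lifts an Adams operation, then $\psi^{p-1}$ is unipotent on $K_*\cot A$.
\end{lemma}
\begin{proof}
Let $s=[x_1]\co F\to F$. By the graded case of Corollary~\ref{MapsFromF}, applied to $\bigoplus_wF_{pw}$, we may take $s$ to multiply weights by $p$. We apply Theorem~\ref{Models} to two formal curves whose models are already known.

The first is $\Z_p\ps y$ with $\delta(y)=0$, modeled by the completion of $\S[y]$. Here $\cot g=\cot s$, so $s$ has finite-dimensional cokernel on $K_*\cot F$. Since $s$ raises weights, $K_*\cot F$ is finitely generated over $K_*[s]$.

The second is $\Z_p\ps{q-1}$ with $\delta(q)=0$, modeled by the completion of the group algebra $\S[\Z]$. Its cotangent fiber is $H\Z_p$~\cite{BM}, which is $K$--acyclic. For $y=q-1$ we have $\delta(y)\equiv y$ modulo $y^2$, so $\cot g=\cot s-1$ by Lemma~\ref{Linearization}. Hence $1-s$ is surjective on $K_*\cot F$. Since $s$ raises weights, the only possible preimage of an element $v$ is $\sum_is^iv$, and this sum must be finite. So $s$ is locally nilpotent, and $K_*\cot F$ is finite-dimensional. The same follows for $\cot A=\cofib(\cot g)$.

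Finally, some power $u=\psi^{(p-1)p^N}$ is the identity on $V/p$. Now $\F_p\otimes\Sigma A=\F_p\otimes^{\mathbf L}_{\O/p}\F_p$ underlies the free simplicial commutative $\F_p$--algebra on $V/p$ in degree $1$, and $u$ acts on it as a map of simplicial commutative algebras. This map is therefore homotopic to the identity, so $u$ acts trivially on $H_*(\cot A;\F_p)$. The telescope of $u-1$ on $\cot A$ is then connective with no mod $p$ homology, and so it is $K$--acyclic. Thus $u-1$ is nilpotent on $K_*\cot A$.
\end{proof}

\section{Spaces of points}

\subsection{Periodic spaces}\label{Recollections}

We recall some results of Bousfield~\cite{Bou94,Bou01}, in the form given in~\cite[Sections 2--3]{Heuts}. The Bousfield--Kuhn functors $\Phi_i$ preserve finite limits, are insensitive to connected covers, and satisfy $\Phi_i\Omega^\infty\simeq L_{T(i)}$. Write $\Phi=\Phi_n$. Fix an $n$--connected finite suspension $C_n$ of type $n$. Fix also a finite suspension $C_{n+1}$ of type $n+1$, at least as connected as $C_n$, whose bottom cell has dimension $d\ge n+10$.

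Let $\Sv$ be the $\infty$--category of $d$--connected $C_{n+1}$--null spaces whose $v_i$--periodic homotopy vanishes for $0\le i<n$. The functor $\Phi$ is conservative on $\Sv$. For a $C_{n+1}$--null space $Y$, let $MY$ be the $d$--connected cover of the fiber of the $C_n$--nullification of $Y\cov d$. Then $MY\in\Sv$, and $MY\to Y$ is a $\Phi$--equivalence. A $C_n$--null space is $C_{n+1}$--null and is killed by $\Phi$.

The spaces $K(\pi,j)$ are $K$--acyclic for $j\ge n+2$~\cite{RW}, so passing to a connected cover of an $(n+2)$--connected space does not change its $K$--homology. The functor $M$ preserves fibers and loop spaces up to such covers, and we ignore these covers in calculations.

Call $Y$ \emph{pure} if $\Phi_iY=0$ for $0<i<n$. The $C_n$--nullification of $Y\cov d$ is then its rationalization. So if $Y$ is pure and $C_{n+1}$--null, the map $MY\to Y\cov d$ is a $K$--equivalence.\footnote{Without purity this fails. See~\cite{BHS} for a study of the difference between periodic homotopy and periodic homology.}

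For an algebra $B$ and a $K(n)$--local $E_\infty$--ring $Q$, let $\Pt(B,Q)$ be the space of $E_\infty$--maps $B\to Q$, pointed by the augmentation. It is $C_{n+1}$--null, and $\Omega\Pt(B,Q)=\Pt(\Sigma B,Q)$. In particular, completing $B$ does not change its base component. Lemma~\ref{PhiOfPoints} gives a natural equivalence
\[\Phi\Pt(B,Q)\simeq\hom(\cot B,Q).\]

\begin{definition}
Suppose that $K_*\cot B$ is finite-dimensional, so that $\cot B$ is $K(n)$--locally dualizable~\cite[Theorem 8.6]{HS}. A \emph{form} of $B$ is a space $Y\in\Sv$ with a map $Y\to\Pt(B,E)$ for which $E\otimes\Phi Y\to\hom(\cot B,E)$ is a $K(n)$--equivalence. The \emph{split form} is $M\Pt(B,L_{K(n)}\S)$.
\end{definition}

Let $B/I^{k+1}$ denote the $k$th Goodwillie approximation to the forgetful functor on algebras, evaluated at $B$. It is the derived quotient of $B$ by products of length greater than $k$. In particular, it is graded if $B$ is, and the fiber of $B/I^{k+1}\to B/I^k$ is $\Sym^k(\cot B)$~\cite{KuhnAQG}. The next result says that all forms have the same homology. It is proved in Appendix~\ref{Appendix}.

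\begin{theorem}\label{FormHomology}
For a form $Y$ of $B$ there is an isomorphism
\[K_*Y\cong\operatorname*{colim}_k\,(K_*(B/I^{k+1}))^\vee,\]
compatible with the evident maps from both sides to the linear dual $(K_*B)^\vee$.
\end{theorem}

\begin{corollary}\label{GradedForms}
If $B$ is graded, then $K_*Y\cong\bigoplus_w(K_*B_w)^\vee$.
\end{corollary}
\begin{proof}
Suppose that $K_*\cot B$ lies in weights $\le N$. Then $K_*(B/I^{k+1})$ agrees with $K_*B$ in weights $\le k$ and vanishes in weights $>kN$.
\end{proof}

\subsection{Computation in the nilpotent case}\label{NilpotentSection}

Let $A$ be a model of $\O$. A map from a connected space $Y$ to $\Pt(A,E)$ gives a ring map $\O\to E^0Y$ which carries $I$ into the reduced cohomology. It extends to a map $E^*\hot\O=E^*\ps y\to E^*Y$. If the reduction $K^*\ps y\to K^*Y$ is an isomorphism, then $K^*Y$ is even, so $E^*Y$ is pro-free~\cite[Proposition 2.5]{HS}, and the original map is an isomorphism as well.

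\begin{theorem}\label{NilpotentHomology}
If $\O$ is nilpotent and $Y$ is any form of $A$, then $E^*\hot\O\cong E^*Y$.
\end{theorem}
\begin{proof}
We must show that $K_*Y\to(K_*A)^\vee$ is injective, with image the $I$--adically continuous functionals. By Theorem~\ref{FormHomology} this does not depend on the form, so let $Y$ be the split form. Theorem~\ref{Models} gives a fiber sequence
\[Y\to Y_2\xrightarrow{g^*}Y_1,\]
where $Y_1$ and $Y_2$ are copies of the split form of $F^{\otimes r}$. Thus $Y$ is the homotopy quotient of $\Omega Y_1$ by $\Omega Y_2$, and there is a strongly convergent bar spectral sequence of coalgebras
\[\Tor^{K_*\Omega Y_2}(K_*,K_*\Omega Y_1)\Rightarrow K_*Y.\]

The indecomposables of the polynomial ring $K_*F^{\otimes r}$ are $U=K_*\otimes V[s]$, where $s^iy_a$ stands for $\delta^iy_a$. So $K_*\Sigma F^{\otimes r}$ is the exterior Hopf algebra on $U$, placed in odd degree. By Corollary~\ref{GradedForms}, $K_*\Omega Y_i$ is the exterior Hopf algebra on the graded dual $U^\vee$.

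The operation $\delta$ is linear modulo decomposables, so $g$ acts on $U$ by $s-\theta$. The full dual of $U^\vee$ is $K_*\otimes V\ps s$. Since $\theta$ is nilpotent modulo $p$, the map $s-\theta$ is injective on this module, and $K_*\otimes V$ maps isomorphically to its cokernel. Therefore the transpose $U^\vee\to U^\vee$ is surjective, and $y_1,\dots,y_r$ form a basis of the functionals on its kernel $J$.

The $E^2$--page is now $\Tor^{\Lambda(J)}(K_*,K_*)$, the divided power coalgebra on $J$. It lies in even total degree, so the spectral sequence collapses. Dually, $K^*Y$ is a complete filtered commutative ring whose associated graded ring is polynomial on $J^\vee$. The classes $y_a$ are pulled back from $Y_2=B\Omega Y_2$. Comparison with the bar spectral sequence of $Y_2$ shows that they lie in filtration $1$ and represent the above basis of $J^\vee$. Hence $K^*Y=K^*\ps{y_1,\dots,y_r}$.
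\end{proof}

\subsection{Loop spaces}

\begin{theorem}\label{Loops}
Suppose that the eigenvalues of $\theta$ lie in $p\Z_p$. For any form $Y$ of $A$, the module $K(n)_*\Omega Y$ has rank $2^r$.
\end{theorem}
\begin{proof}
A connected cover of $\Omega Y$ is a form of $\Sigma A$, so we may again take $Y$ to be split. Looping the fiber sequence above gives a spectral sequence of algebras
\[\Tor^{K(n)_*\Omega^2Y_2}(K(n)_*,K(n)_*\Omega^2Y_1)\Rightarrow K(n)_*\Omega Y.\]
By Corollary~\ref{GradedForms}, $K(n)_*\Omega^2Y_i=H^{\otimes r}$, where the bicommutative Hopf algebra $H$ is the graded dual of $K(n)_*\Sigma^2F$. The bar spectral sequence for $\Sigma^2F$ is a divided power coalgebra on the double suspensions of the $x_i$, and it collapses. Hence
\[H=K(n)_*[\xi_0,\xi_1,\dots],\]
where $\xi_i$ is dual to the double suspension of $x_i$ and has weight $p^i$ and degree $-2$.

Choose coordinates in which $\theta$ is triangular. By Lemma~\ref{Linearization}, the map $h\co H^{\otimes r}\to H^{\otimes r}$ induced by $g$ is a triangular matrix in the abelian category of bicommutative Hopf algebras. Each diagonal entry has the form $s_*-e_*$, where $s=[x_1]$ and $e=[cx_0]$ for some $c\in p\Z_p$. We take $e$ to be graded.

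Let $H_i\subset H$ be the Hopf subalgebra generated by $\xi_0,\dots,\xi_i$, with $H_{-1}=K(n)_*$. The map $s_*$ divides weights by $p$, kills $\xi_0$, and sends $\xi_i$ to $\xi_{i-1}$ modulo decomposables. The map $e_*$ preserves weights and vanishes on indecomposables. So both carry $H_i$ into $H_{i-1}$. For $i\ge1$, consider the induced maps
\[H_i\mm H_{i-1}=K(n)_*[\xi_i]\longrightarrow K(n)_*[\xi_{i-1}]=H_{i-1}\mm H_{i-2}.\]
Here $s_*$ is an isomorphism. By weight, $e_*(\xi_i)=a\xi_{i-1}^p$ for some $a\in K(n)_{2p-2}$, and this group vanishes because $n\ge2$. It follows that $s_*-e_*$ is surjective, with Hopf kernel $H_0$.

Consequently $h$ is surjective, and its kernel $H'$ is an iterated extension of $r$ copies of $K(n)_*[\xi_0]$. In particular $H'$ is smooth of dimension $r$. Since $H^{\otimes r}$ is flat over $H'$, the $E^2$--page is $\Tor^{H'}(K(n)_*,K(n)_*)$. This is an exterior algebra on $r$ classes in filtration $1$, so the spectral sequence collapses.
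\end{proof}

\subsection{The determinantal form}\label{DetSection}

We use the following results of Westerland~\cite[Theorem 1.2, Propositions 3.10 and 3.12]{Westerland}. There are $E_\infty$--maps
\[L_{K(n)}\Sigma^\infty_+K(\Z_p,n+1)\to R\to E,\]
of which the first is a localization. The Hopf algebra $K_*K(\Z_p,n+1)$ is the algebra $C(\Z_p,K_*)$ of continuous functions, and the first map induces the restriction to $K_*R=C(\Z_p^\times,K_*)$. Multiplication by $\ell$ on $\Z_p$ induces an $E_\infty$--automorphism $\gamma$ of $R$, which acts on $K_*R$ by translation by $\ell$.

The composite $R\to E\to K$ induces an algebra map $K_*R\to K_*$, which must be evaluation at a point of $\Z_p^\times$. It follows that the class $q\in E^0K(\Z_p,n+1)$ defined by the displayed maps satisfies $E^*K(\Z_p,n+1)=E^*\ps{q-1}$.

\begin{definition}
For an algebra $A$ with an endomorphism $\psi$, let $\X(A,\psi)$ be the homotopy equalizer of
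\[\psi^*,\gamma_*\co\Pt(A,R)\rightrightarrows\Pt(A,R).\]
\end{definition}

\begin{lemma}\label{DetForm}
If $(A,\psi)$ models a formal $\delta$--variety with an Adams operation, then $M\X(A,\psi)$ is a form of $A$.
\end{lemma}
\begin{proof}
The spectrum $\Phi\X(A,\psi)$ is the fiber of $\gamma_*-\psi^*$ on $\hom(\cot A,R)$. Put $N=(K_*\cot A)^\vee$. By dualizability,
\[K_*\hom(\cot A,R)=C(\Z_p^\times,N).\]
By Lemma~\ref{Finiteness}, the order of $\psi^*$ on $N$ divides $(p-1)p^j$ for some $j$. So there is a continuous action of $\Z_p^\times$ on $N$ in which $\ell$ acts by $\psi^*$. Untwisting by this action converts $\gamma_*-\psi^*$ into $\gamma_*-1$, up to an automorphism. The latter is surjective, because $\Z_p^\times$ is procyclic of order divisible by $p^\infty$, and its kernel consists of the constant functions. Thus $K_*\Phi\X(A,\psi)$ is the module of equivariant functions $\Z_p^\times\to N$, and evaluation at any point identifies it with $N$. This says that $E\otimes\Phi\X(A,\psi)\to\hom(\cot A,E)$ is an equivalence modulo $\mathfrak m$.
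\end{proof}

\subsection{Removing the lower heights}

The functor $M$ destroys $K(\Z_p,n+1)$, so we need a gentler way to make $\X(A,\psi)$ pure. Let $P$ be nullification with respect to
\[C_n\vee K(\Z_{(p)},n+1),\]
and let $\overline PY$ be the fiber of $Y\to PY$. We use standard properties of nullification~\cite[Chapter 1]{Farjoun}. The functor $P$ preserves finite products. The $P$--acyclic spaces are closed under pointed colimits and under extensions by fibrations, and $\overline PY$ is $P$--acyclic. Maps from a $P$--acyclic space to $Y$ lift uniquely to $\overline PY$.

For our choice of $P$, the acyclic spaces are $n$--connected. They include $K(\pi,j)$ for every $\Z_{(p)}$--module $\pi$ and every $j\ge n+1$. Hence they include all $d$--connected rational spaces, since these are built from rational spheres, each of which has at most two homotopy groups.

Call $Y$ \emph{tame} if it admits a map to a $P$--local space which is a $\Phi_i$--equivalence for $0<i<n$. This depends only on the base component of $Y$.\footnote{The notion is a variant of Bousfield's durability~\cite{Bou99}.}

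\begin{lemma}\label{Tame}
If $Y$ is tame, then $\overline PY$ is pure. For a model $A$ with an endomorphism $\psi$, the space $\X(A,\psi)$ is tame.
\end{lemma}
\begin{proof}
Let $Y'$ be the fiber of a map exhibiting $Y$ as tame. It is pure, so the $C_n$--nullification of $Y'\cov d$ is rational. Hence $Y'\cov d$ is $P$--acyclic, and then so is $Y'\cov n$. Maps from $P$--acyclic spaces to $Y$ lift uniquely to $Y'\cov n$. Therefore $\overline PY\simeq Y'\cov n$, which is pure.

In particular, tameness is always exhibited by the natural map $Y\to PY$. It follows that finite limits of tame spaces are tame. For a $p$--local spectrum $N$, the map
\[\Omega^\infty N\to\Omega^\infty L_{T(1)\vee\dots\vee T(n-1)}N\]
shows that $\Omega^\infty N$ is tame. Indeed, $C_n$ is $T(i)$--acyclic for $0<i<n$, and so is $K(\Z_{(p)},n+1)$ by~\cite{CSY}.

By Lemma~\ref{Finiteness}, $\Pt(F,R)=\Pt(F^{(w)},R)$ for large $w$. This space is obtained from infinite loop spaces by taking finitely many fibers, so it is tame. By Theorem~\ref{Models}, $\Pt(A,R)$ is tame, and hence so is $\X(A,\psi)$.
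\end{proof}

For a formal $\delta$--variety with an Adams operation, we now set
\[Z(\O,\psi)=\overline P\X(A,\psi).\]
By Corollary~\ref{Pairs}, this is a contravariant functor to the homotopy category of pointed spaces. Evaluation gives a natural ring map $\O\to R^0Z(\O,\psi)$. The space $Z(\O,\psi)$ is $n$--connected, pure, and $C_{n+1}$--null, and $MZ(\O,\psi)\simeq M\X(A,\psi)$.

\begin{lemma}\label{LerayHirsch}
Let $Z$ be an $n$--connected space. Suppose that there are classes $y_1,\dots,y_r\in\widetilde K^0Z$ with $K^*(Z\cov d)=K^*\ps y$. Then
\[K^*Z=\bigl(K^*K(\pi_{n+1}Z,n+1)\bigr)\ps y.\]
\end{lemma}
\begin{proof}
Only finitely many monomials in the $y_a$ are nonzero on any given element of $K_*Z$. So the monomials define a $K$--module map $K\wedge Z_+\to\bigvee K$, and it restricts to an equivalence on the fiber $Z\cov d$ of $Z\to\tau_{\le d}Z$. As in the Leray--Hirsch theorem, the resulting map $K\wedge Z_+\to(\tau_{\le d}Z)_+\wedge\bigvee K$ is an equivalence. Finally, $\tau_{\le d}Z\to K(\pi_{n+1}Z,n+1)$ has $K$--acyclic fiber.
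\end{proof}

\begin{proof}[Proof of the realization theorem]
If $\O$ is nilpotent, then $K^*(Z(\O,\psi)\cov d)=K^*\ps y$, by purity, Lemma~\ref{DetForm}, and Theorem~\ref{NilpotentHomology}. By Lemma~\ref{LerayHirsch}, the space $Z(\O,\psi)\cov{n+1}$ has the same $K$--cohomology. Its $E$--cohomology is therefore $E^*\hot\O$.
\end{proof}

\section{Compact Lie groups}

We keep the notation of Example~\ref{LieExample}. Write $(A_G,\psi)$ for the model of $(\O_G,\psi^\ell)$, and put $Z_G=Z(\O_G,\psi^\ell)$ and $\pi(G)=\pi_1G\otimes\Z_p$. Then $Z_G$ is covariant in $G$. Conjugate homomorphisms induce the same map on representation rings, so they induce homotopic maps of the spaces $Z_G$.

\subsection{Tori}

Let $T$ be a torus with character lattice $T^*$. By uniqueness of models, $A_T$ is the completion of the group algebra $\S[T^*]$, and $\psi$ is induced by multiplication by $\ell$. In particular, $\cot A_T=H\Z_p\otimes T^*$ is $K$--acyclic.

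The first map of Section~\ref{DetSection} is adjoint to a map of spectra $\Sigma^{n+1}H\Z_p\to\mathrm{gl}_1R$ which intertwines multiplication by $\ell$ with $\gamma$. Pairing with characters gives a map
\[K(\pi(T),n+1)\to\Map(HT^*,\mathrm{gl}_1R)=\Pt(\S[T^*],R).\]
Its composites with $\psi^*$ and with $\gamma_*$ are both naturally identified with its precomposite with multiplication by $\ell$. So it lifts to the base component of $\X(A_T,\psi)$. Its source is $P$--acyclic, so it lifts further to a map
\[\kappa_T\co K(\pi(T),n+1)\to Z_T,\]
natural in $T$. A character $\chi$ pulls back along $\kappa_T$ to $\chi^*q$. Hence $\kappa_T$ induces an isomorphism $E^*\hot\O_T\cong E^*K(\pi(T),n+1)$.

\subsection{The general case}

Let $T$ be a maximal torus of $G$. The composite
\[\pi(T)\xrightarrow{\kappa_T}\pi_{n+1}Z_T\to\pi_{n+1}Z_G\]
is $W$--invariant, since the restriction $\O_G\to\O_T$ is. As $p$ is odd, the module of coinvariants $\pi(T)_W$ is the quotient of $\pi(T)$ by the coroots, which is $\pi(G)$. We obtain a homomorphism $\pi(G)\to\pi_{n+1}Z_G$. It is independent of $T$ and natural in $G$, because maximal tori are conjugate and the image of a torus lies in a maximal torus.

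\begin{definition}
The \emph{determinantal classifying space} of $G$ is the homotopy pullback
\[B_nG=Z_G\times_{K(\pi_{n+1}Z_G,\,n+1)}K(\pi(G),n+1).\]
\end{definition}

Pointed mapping spaces between Eilenberg--Mac Lane spaces of the same degree are discrete, so this pullback is functorial in the homotopy category. The space $B_nG$ is $n$--connected, with $\pi_{n+1}B_nG=\pi(G)$ and $B_nG\cov d\simeq Z_G\cov d$. It inherits the ring map $\O_G\to R^0B_nG$.

\begin{proof}[Proof of the main theorem]
For a torus, $\Phi Z_T=0$, so $Z_T\cov d$ is $K$--acyclic by purity. Lemma~\ref{LerayHirsch} with $r=0$ shows that $B_nT\to K(\pi(T),n+1)$ is a $K$--equivalence, and $\kappa_T$ provides a natural section of it. This proves (1) for tori, and the first statement of (2).

For general $G$, the composite $A_S\to A_G\to A_{G'}$ is null by Theorem~\ref{Models}. The resulting map $\S\otimes_{A_S}A_G\to A_{G'}$ is an isomorphism on mod $p$ homology, by Example~\ref{LieExample}, and so it is an equivalence. Since $\cot A_S$ is $K$--acyclic, $\cot A_G\to\cot A_{G'}$ is a $K$--equivalence. Hence $MZ_{G'}\simeq MZ_G$. The variety $\O_{G'}$ is nilpotent, so purity, Lemma~\ref{DetForm}, and Theorem~\ref{NilpotentHomology} give
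\[K^*(B_nG\cov d)=K^*\ps{y_1,\dots,y_r}.\]
The classes $y_a$ are defined on all of $B_nG$. The map from $B_nG$ to $K(\pi(G),n+1)=K(\pi(S),n+1)$ factors through the $K$--equivalence $B_nS\to K(\pi(S),n+1)$. So Lemma~\ref{LerayHirsch} and the case of tori give
\[K^*B_nG=(K^*B_nS)\ps y=(K^*\otimes\O_S)\ps y=K^*\otimes\O_G.\]
This proves (1). Since $E^0$ is a product of copies of $\Z_p$, the functor $E^*\hot(-)$ commutes with $W$--invariants. The rest of (2) therefore follows from $\O_G=(\O_T)^W$.

The algebra $A_{G\times H}$ is the completion of $A_G\otimes A_H$. So the map
\[\X(A_{G\times H},\psi)\to\X(A_G,\psi)\times\X(A_H,\psi)\]
is an equivalence on base components. The remaining steps of the construction preserve finite products. Conjugate homomorphisms agree on $Z_G$ and on $\pi(G)$, and (3) follows.

If $G$ is simply connected, then $B_nG=Z_G\cov{n+1}$, and we have just seen that $MZ_G\to B_nG$ is a $K$--equivalence. The space $MZ_G$ is the classifying space of its loop group. By Example~\ref{LieExample} and Theorem~\ref{Loops}, the $K(n)$--homology of this group has rank $2^r$. This proves (4).
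\end{proof}

\begin{remark}
For $G=SU(2)$, part (4) gives a topological group at each height whose reduced $K(n)$--homology has rank one. It is the determinantal analogue of the unit quaternions.
\end{remark}

\section{Some open questions}

\subsection{The primes $2$ and $3$}

At $p=3$, the estimate in Lemma~\ref{Negligible} is too weak to make the components of $\Map(A,B)$ simply connected. We used this both for functoriality and for the $W$--invariance needed to define $B_nG$. At $p=2$ there is the further difficulty that $\Z_2^\times$ is not procyclic. We do not know whether the main theorem holds at these primes.

\subsection{Coherence and geometry}

We have constructed the Whitney sum only up to homotopy. It would be valuable to refine it to an $E_\infty$--structure and to compare the group completion with Westerland's analogue of $BU$. Peterson also asks what kind of geometric object the analogues of $BU(m)$ classify. Our spaces classify principal bundles for their loop groups, but we have no geometric description of these bundles, and that part of his question remains open.

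\appendix
\section{The homology of a form}\label{Appendix}

We prove Theorem~\ref{FormHomology} from two results of Heuts~\cite[Section 2]{Heuts}.
\begin{itemize}
\item The adjoint functors $L_{T(n)}\Sigma^\infty$ and $M\Omega^\infty$ exhibit $T(n)$--local spectra as the stabilization of $\Sv$.
\item For $Y\in\Sv$, the spectrum $L_{T(n)}\Sigma^\infty Y$ has a natural exhaustive increasing filtration $\Fil_kY$, $k\ge1$, with layers $\gr_kY\simeq L_{T(n)}\Sym^k\Phi Y$.
\end{itemize}
We also use Kuhn's theorem that homotopy orbits and homotopy fixed points of finite groups agree $T(n)$--locally, and hence $K(n)$--locally~\cite{KuhnTate}. Tensor powers of local spectra are understood to be localized.

\subsection{Infinite loop spaces}

For a $T(n)$--local spectrum $N$, the diagonal and the counit give a natural map
\[\Delta_k\co L_{T(n)}\Sigma^\infty M\Omega^\infty N\to(N^{\otimes k})^{h\Sigma_k}.\]

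\begin{lemma}\label{Diagonal}
The map $\Delta_k$ is canonically null on $\Fil_{k-1}$, and it induces an equivalence $\gr_kM\Omega^\infty N\simeq(N^{\otimes k})^{h\Sigma_k}$.
\end{lemma}
\begin{proof}
A natural map into $(N^{\otimes k})^{h\Sigma_k}$ is the same as a $\Sigma_k$--equivariant map from the $k$th cross-effect of its source to $N_1\otimes\dots\otimes N_k$. The $k$th cross-effect of $\Fil_{k-1}$ vanishes, which gives the first claim.

The target is $k$--homogeneous by Kuhn's theorem, and $\gr_k$ is the $k$th Goodwillie layer of the source. So it suffices to show that $\Delta_k$ is an equivalence on multilinearized $k$th cross-effects. On cross-effects it is the tensor product of the counits $L_{T(n)}\Sigma^\infty M\Omega^\infty N_i\to N_i$. The counit of a stabilization is a linearization, and the claim follows.
\end{proof}

Let $Q$ be a $K(n)$--local $E_\infty$--ring. Evaluation and restriction to $\Fil_1$ give a natural map from the augmentation ideal of $B$ to $\hom(\Phi\Pt(B,Q),Q)$. The target is a linear functor of $B$, so this map factors canonically through the linearization $\cot B$. Taking adjoints gives a map
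\[c\co\Phi\Pt(B,Q)\to\hom(\cot B,Q),\]
natural in $B$ and $Q$. It is a version of the comparison map of Behrens and Rezk~\cite{BR}.

\begin{lemma}\label{PhiOfPoints}
The map $c$ is an equivalence.
\end{lemma}
\begin{proof}
If $B=\Sym N$, then $\Pt(B,Q)=\Omega^\infty\hom(N,Q)$, and this is the case $k=1$ of Lemma~\ref{Diagonal}. Every algebra is a colimit of free ones, so it remains to see that $\Phi$ preserves limits of $C_{n+1}$--null spaces. Let $v$ be a $v_n$ self-map of a finite complex $C$ of type $n$. After suspending $C$ enough, $v$ acts invertibly on $\Map_*(C,Y)$ for all $C_{n+1}$--null $Y$. This mapping space is then the zeroth space of the periodic spectrum $\hom(\Sigma^\infty C,\Phi Y)$, and it commutes with limits in $Y$.
\end{proof}

\subsection{Comparison of the two towers}

\begin{proof}[Proof of Theorem~\ref{FormHomology}]
We discard the unit summands and write $I/I^{k+1}$ for the reduced part of $B/I^{k+1}$. Put $\mathcal TB=M\Pt(B,E)$. By Lemma~\ref{PhiOfPoints}, the tower of functors $B\mapsto\hom(\Fil_k\mathcal TB,E)$ has layers $H_k(\cot B)$, where
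\[H_k(N)=\hom(\Sym^k\hom(N,E),E).\]
The functor $H_k$ is $k$--excisive, and hence so is the $k$th stage of the tower. Evaluation therefore extends uniquely to a map of towers
\[I/I^{k+1}\to\hom(\Fil_k\mathcal TB,E).\]
Let $\alpha\co\Sym^k(\cot B)\to H_k(\cot B)$ be the induced map of layers.

We first show that $\alpha$ depends only on $\cot B$. The functor $\cot$ has a right adjoint $\triv$, the trivial square-zero extension. So natural maps $\Sym^k\circ\cot\to H_k\circ\cot$ correspond to natural maps $\Sym^k\circ\cot\circ\triv\to H_k$. The bar resolution shows that $\cot\triv N$ is the sum of $N$ and of homogeneous functors of degree at least $2$. Hence the counit $\Sym^k(\cot\triv N)\to\Sym^kN$ is an equivalence on $k$--excisive approximations. It follows that $\alpha$ is induced by a natural map $\alpha'\co\Sym^k\to H_k$.

We can identify $\alpha'$ by taking $B=\Sym N$. Then $\mathcal TB=M\Omega^\infty N'$, where $N'=\hom(N,E)$. On the summand $\Sym^kN$ of $B$, evaluation is adjoint to the composite of $\Delta_k$ with the multiplication map
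\[\mu\co(N'^{\otimes k})^{h\Sigma_k}\to\hom(\Sym^kN,E).\]
By Lemma~\ref{Diagonal}, $\alpha'$ is therefore adjoint to the composite of $\mu$ with an equivalence $\Sym^kN'\simeq(N'^{\otimes k})^{h\Sigma_k}$ which is natural in the $T(n)$--local spectrum $N'$.

Now let $Y$ be a form of $B$, and put $N=\cot B$. The structure map of $Y$ lifts to $\mathcal TB$. We obtain compatible maps
\[L_{K(n)}(E\otimes\Fil_kY)\to\hom(I/I^{k+1},E).\]
By the preceding paragraph, the induced map of $k$th layers is equivalent to
\[L_{K(n)}\bigl(E\otimes((\Phi Y)^{\otimes k})^{h\Sigma_k}\bigr)\to\hom(N^{\otimes k},E)^{h\Sigma_k}.\]
This is an equivalence: $N$ is $K(n)$--locally dualizable, $L_{K(n)}(E\otimes\Phi Y)\simeq\hom(N,E)$ by hypothesis, and the homotopy fixed points commute with tensoring by Kuhn's theorem. So the map of filtrations is an equivalence at each stage. Reducing modulo $\mathfrak m$ and passing to the colimit over $k$ gives the required isomorphism. It is compatible with the maps to $(K_*B)^\vee$ because the map of towers extends evaluation.
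\end{proof}

\begin{thebibliography}{99}

\bibitem{AGM} \textbf{J\,F Adams}, \textbf{J\,H Gunawardena}, \textbf{H Miller}, \emph{The Segal conjecture for elementary abelian $p$-groups}, Topology 24 (1985) 435--460

\bibitem{BHS} \textbf{S Barkan}, \textbf{G Heuts}, \textbf{Y Shi}, \emph{On periodic homotopy and homology equivalences of spaces}, arXiv:2604.10867

\bibitem{BM} \textbf{M Basterra}, \textbf{M\,A Mandell}, \emph{Homology and cohomology of $E_\infty$ ring spectra}, Math. Z. 249 (2005) 903--944

\bibitem{BR} \textbf{M Behrens}, \textbf{C Rezk}, \emph{The Bousfield--Kuhn functor and topological Andr\'e--Quillen cohomology}, Invent. Math. 220 (2020) 949--1022

\bibitem{Bou94} \textbf{A\,K Bousfield}, \emph{Localization and periodicity in unstable homotopy theory}, J. Amer. Math. Soc. 7 (1994) 831--873

\bibitem{Bou99} \textbf{A\,K Bousfield}, \emph{The $K$-theory localizations and $v_1$-periodic homotopy groups of $H$-spaces}, Topology 38 (1999) 1239--1264

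\bibitem{Bou01} \textbf{A\,K Bousfield}, \emph{On the telescopic homotopy theory of spaces}, Trans. Amer. Math. Soc. 353 (2001) 2391--2426

\bibitem{CNY} \textbf{S Carmeli}, \textbf{T Nikolaus}, \textbf{A Yuan}, \emph{Maps between spherical group rings}, arXiv:2405.06448

\bibitem{CSY} \textbf{S Carmeli}, \textbf{T\,M Schlank}, \textbf{L Yanovski}, \emph{Ambidexterity in chromatic homotopy theory}, Invent. Math. 228 (2022) 1145--1254

\bibitem{CE} \textbf{A Clark}, \textbf{J Ewing}, \emph{The realization of polynomial algebras as cohomology rings}, Pacific J. Math. 50 (1974) 425--434

\bibitem{Farjoun} \textbf{E Dror Farjoun}, \emph{Cellular spaces, null spaces and homotopy localization}, Lecture Notes in Mathematics 1622, Springer (1996)

\bibitem{Heuts} \textbf{G Heuts}, \emph{Lie algebras and $v_n$-periodic spaces}, Ann. of Math. (2) 193 (2021) 223--301

\bibitem{HeutsKoszul} \textbf{G Heuts}, \emph{Koszul duality and a conjecture of Francis--Gaitsgory}, arXiv:2408.06173

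\bibitem{HS} \textbf{M Hovey}, \textbf{N\,P Strickland}, \emph{Morava $K$-theories and localisation}, Mem. Amer. Math. Soc. 139 (1999)

\bibitem{KuhnTate} \textbf{N\,J Kuhn}, \emph{Tate cohomology and periodic localization of polynomial functors}, Invent. Math. 157 (2004) 345--370

\bibitem{KuhnAQG} \textbf{N\,J Kuhn}, \emph{Localization of Andr\'e--Quillen--Goodwillie towers, and the periodic homology of infinite loopspaces}, Adv. Math. 201 (2006) 318--378

\bibitem{MP} \textbf{S\,A Mitchell}, \textbf{S\,B Priddy}, \emph{Stable splittings derived from the Steinberg module}, Topology 22 (1983) 285--298

\bibitem{Nakaoka} \textbf{M Nakaoka}, \emph{Cohomology mod $p$ of symmetric products of spheres}, J. Inst. Polytech. Osaka City Univ. Ser. A 9 (1958) 1--18

\bibitem{Peterson} \textbf{E Peterson}, \emph{Coalgebraic formal curve spectra and the annular tower}, arXiv:1904.10849

\bibitem{RW} \textbf{D\,C Ravenel}, \textbf{W\,S Wilson}, \emph{The Morava $K$-theories of Eilenberg--Mac Lane spaces and the Conner--Floyd conjecture}, Amer. J. Math. 102 (1980) 691--748

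\bibitem{Rognes} \textbf{J Rognes}, \emph{Stably dualizable groups}, Mem. Amer. Math. Soc. 192 (2008), arXiv:math/0502184

\bibitem{Szafarczyk} \textbf{R Szafarczyk}, \emph{An obstruction to lifting schemes to spectral schemes}, arXiv:2607.11853

\bibitem{Welcher} \textbf{P\,J Welcher}, \emph{Symmetric fiber spectra and $K(n)$-homology acyclicity}, Indiana Univ. Math. J. 30 (1981) 801--812

\bibitem{Westerland} \textbf{C Westerland}, \emph{A higher chromatic analogue of the image of $J$}, Geom. Topol. 21 (2017) 1033--1093

\end{thebibliography}

\end{document}
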